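# Slope gaps and expanding horocycles on every translation surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every translation surface has a slope gap distribution. Its tail has order $t^{-r-1}$, where $r$ is the rank of the orbit closure. The main step is a rigidity theorem for horocycle-invariant measures. It implies that expanding horocycle arcs equidistribute in every orbit closure, with no averaging in time.

## 1. Results

Let $G=\mathrm{SL}_2(\mathbb R)$, $a_t=\operatorname{diag}(e^t,e^{-t})$, $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $U=\{u_s\}$. Let $k_\theta$ be rotation by $\theta$. Surfaces have area one and genus $\mathsf g\ge2$. By [EM, EMM], the orbit closure $\mathcal M=\overline{Gx}$ of a surface $x$ is an affine invariant manifold, with a natural probability measure $\mu_{\mathcal M}$. Its *rank* $\operatorname{rk}\mathcal M$ is half the dimension of the image of its tangent space in absolute cohomology.

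Let $\mathbb S_R$ be the set of slopes $v_2/v_1$ of saddle connections of $x$ with $0<v_1\le R$. Write $\mathbb S_R\cap[0,1]=\{s_1<\dots<s_{N(R)}\}$.

**Theorem A.** *Let $x$ be any translation surface and let $\mathcal M=\overline{Gx}$.*

1. *We have $N(R)\sim c_{\mathcal M}R^2$ with $c_{\mathcal M}>0$. There is a probability density $F_{\mathcal M}$ such that, for every interval $I$,*
$$\frac{\#\{i:R^2(s_{i+1}-s_i)\in I\}}{N(R)}\longrightarrow\int_I F_{\mathcal M}.$$
2. *As $t\to\infty$,* $\displaystyle\int_t^\infty F_{\mathcal M}\asymp t^{-\operatorname{rk}\mathcal M-1}$.
3. *The support of $F_{\mathcal M}$ contains $0$ if and only if $x$ is not a Veech surface.*

So the tail is quadratic exactly in rank one. For a generic surface of genus $\mathsf g$ it has order $t^{-\mathsf g-1}$.

**Theorem B.** *For every $x$, every bounded interval $I$ and every bounded continuous $\varphi$,*
$$\frac1{|I|}\int_I\varphi(a_tu_sx)\,ds\longrightarrow\int\varphi\,d\mu_{\overline{Gx}}\qquad(t\to\infty).$$
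*The same holds with $k_s$ in place of $u_s$.*

By the argument of Eskin and Masur [EMa], the numbers of saddle connections and of cylinders of length at most $R$ therefore have exact quadratic asymptotics on every translation surface.

**Theorem C.** *Let $\nu$ be a $U$-invariant probability measure on an affine invariant manifold $\mathcal M$. Suppose that for every proper affine invariant $\mathcal N\subset\mathcal M$, including $\mathcal N=\emptyset$, there are $t_j\to\infty$ such that $\{a_{-t_j}\nu\}$ is tight in $\mathcal M\setminus\mathcal N$. Then $\nu=\mu_{\mathcal M}$.*

### Previous work

Gap distributions were known to exist for Masur–Veech almost every surface [AC], for Veech surfaces [ACL, UW], and for special families such as doubled slit tori [Sa]. Kumanduri, Sanchez and Wang [KSW] proved that Veech surfaces have quadratic tails and asked what happens for other surfaces. Fu and Sanchez [FS] recently proved existence and regularity of gap distributions of directions for generic points of an affine measure, assuming that circle averages converge. Theorem A(1) is unconditional and covers every surface. Part (2) determines the tail exponent in all cases. Part (3) answers a question in [ACL, §5].

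Theorem B was known after averaging over $t$ [EMM], and outside a set of times of density zero [Fo2]. The published cases of full convergence at every point lie in rank one; see [EMaMo, BSW, CWY]. Fu and Sanchez report that Solan has announced the convergence of circle averages at generic points of every affine measure. I know this announcement only through [FS]. It may include the circle case of Theorem B and the counting consequence, and I claim no priority for those statements. Nothing below depends on it.

We obtain no rate of convergence, and we do not address piecewise analyticity of $F_{\mathcal M}$.

### Method

Sections 3–5 show that the measures in Theorem C have full dimension in the absolute periods, transversally to the $G$-orbits. Section 6 then finds pairs of points to which Ratner's shearing argument [Ra] applies; compare [BSW, CWY]. Section 7 treats gaps.

The scheme of obtaining an initial dimension from a closing lemma and then increasing it comes from [BFLM, LMW]. Lemma 5 is a form of the multislicing of Bénard and He [BH]. Lemma 7(b) adapts Bourgain's approach to projection theorems [Bo].

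## 2. Preliminaries

Fix $\mathcal M$ and put $\mu=\mu_{\mathcal M}$. As usual, we pass to a finite manifold cover of the stratum with labelled zeros, and regard $\mathcal M$ as a manifold immersed in it.

The cone over $\mathcal M$ is locally an open subset of $\mathcal T\times\mathcal T$, where $\mathcal T\subset H^1(S,\Sigma;\mathbb R)$. We write $x=(\xi,\eta)$ for the real and imaginary periods. Let $p$ be the projection to $H^1=H^1(S;\mathbb R)$ and $\langle\cdot,\cdot\rangle$ the intersection form. Put
$$\mathfrak R=\mathcal T\cap\ker p,\qquad P_x=\operatorname{span}(p\xi,p\eta),\qquad H_x=P_x^\perp\cap p(\mathcal T).$$
Let $d=\dim\mathfrak R$ and $n=\dim H_x=2\operatorname{rk}\mathcal M-2$. The bundle $\mathfrak R$ is trivial. The notation $x+v$ means the endpoint of the straight path in period coordinates with initial velocity $v$. This operation is $G$-equivariant and continuous on an open domain.

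Let $\mathsf A_t\varphi(x)$ be the average of $\varphi(a_tk_\theta x)$ over $\theta$. We use the following known results.

**(F1)** Every ergodic probability measure invariant under $U$ and all $a_t$ is affine. There are countably many affine invariant manifolds [EM, EMM].

**(F2)** [EMM, Prop. 2.13] For each proper $\mathcal N$ there is a rotation-invariant function $f_{\mathcal N}\ge1$ which is locally bounded off $\mathcal N$ and whose sublevel sets are precompact in $\mathcal M\setminus\mathcal N$. It satisfies $f_{\mathcal N}(gx)\le C\|g\|^Cf_{\mathcal N}(x)$. There is $b$ such that, for each $c>0$, we have $\mathsf A_tf_{\mathcal N}\le cf_{\mathcal N}+b$ for all large $t$. Put $f=f_\emptyset$.

**(F3)** Parallel transport by $g$ distorts the Hodge norm by at most $\|g\|$. On $P_x^\perp$, the logarithmic derivative of this norm along $a_t$ has absolute value strictly less than $1$ [Fo1]. There is a continuous norm on $\mathcal T^2$ which the derivative of $g$ distorts by at most $\|g\|^2$ [AGY].

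**(F4)** The algebraic hull of the $G$-cocycle on $P\oplus H$ is $\mathrm{SL}_2\times\mathrm{Sp}(H)$ [EFW, Thm. 1.2]. If $n>0$, the Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_n$ of $H$ satisfy $\lambda_1>0$ [Fi]. They are symmetric about $0$, and $\lambda_1<1$ by (F3).

**(F5)** On surfaces without horizontal saddle connections, $\operatorname{Rel}_zx=x+(z,0)$ defines an action of $\mathfrak R$. It preserves $\mu$, commutes with $U$, and satisfies $a_t\operatorname{Rel}_z=\operatorname{Rel}_{e^tz}a_t$ [MW, BSW].

Suppose $\varphi\ge0$ is rotation-invariant and $\varphi(gx)\le C\|g\|^C\varphi(x)$. Writing $u_s$ as a lower triangular matrix times a rotation gives
$$\int_0^1\varphi(a_tu_sx)\,ds\ll\mathsf A_t\varphi(x)\qquad(t\ge0).\tag{1}$$

### The class $\Omega$

Let $\Omega$ be the set of measures satisfying the hypothesis of Theorem C. It is invariant under every $a_t$.

**Lemma 1.** *The integrals $\int f_{\mathcal N}\,d\nu$ are bounded uniformly over $\nu\in\Omega$. Almost every ergodic component of $\nu\in\Omega$ lies in $\Omega$. Finally, $\frac1T\int_0^Ta_t\nu\,dt\to\mu$ uniformly over $\Omega$.*

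*Proof.* By $U$-invariance, (1) and (F2), there are $c_j\to0$ with
$$\int\min(f_{\mathcal N},L)\,d\nu\le\int\min\big(C(c_jf_{\mathcal N}+b),L\big)\,d(a_{-t_j}\nu).$$
By tightness, the right side has upper limit at most $Cb$. Let $L\to\infty$.

By Fatou's lemma, almost every ergodic component $\nu'$ satisfies $\liminf_j\int f_{\mathcal N}\,d(a_{-j}\nu')<\infty$ for all $\mathcal N$. So it lies in $\Omega$.

Any limit of the time averages, with $\nu$ allowed to vary, is a probability measure invariant under $U$ and $a_t$. It gives each $\mathcal N$ measure zero, so it equals $\mu$ by (F1). ∎

**Asymptotic conventions.** An *admissible sequence* is a sequence $R\to\infty$ together with measures $\nu=\nu_R\in\Omega$. The random point $x$ has law $\nu$. "With high probability" (whp) means with probability tending to $1$ along every admissible sequence. We write $X\succeq Y$ if, for each $\epsilon>0$, $X\ge Y-\epsilon$ whp. Terms $o(\cdot)$ are meant in probability.

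The class $\Omega$ is tight. In proving such statements we may therefore assume that the finitely many random surfaces involved lie in a fixed compact set. Multiplicative constants may depend on that set.

**Lemma 2.** *Consider a continuous $G$-invariant subbundle of a tensor power of $H^1$, with cocycle $B$ and top exponent $\lambda$ for $\mu$.*

*(a) We have $\|B(a_R,x)\|\le e^{\lambda R+o(R)}$.*

*(b) Suppose the bundle comes from an irreducible representation of $\mathrm{SL}_2\times\mathrm{Sp}(H)$. Let $w$ be a random unit vector over $x$, and let $s$ be uniform in $[0,1]$ and independent of $(x,w)$. Then $\|B(a_Ru_s,x)w\|=e^{\lambda R+o(R)}$.*

*Proof.* (a) For fixed $L$,
$$\log\|B(a_R,x)\|\le\int_0^RL^{-1}\log\|B(a_L,a_tx)\|\,dt+O(L).$$
The function $L^{-1}\log\|B(a_L,\cdot)\|$ is bounded and continuous, and tends to $\lambda$ in $L^1(\mu)$ as $L\to\infty$. Apply Lemma 1.

(b) Average the law of $a_tu_s(x,[w])$ over $0\le t\le R$. Any limit is a measure on the projective bundle which is invariant under $U$ and $a_t$ and projects to $\mu$. By (F4) the bundle has no proper nonzero measurable $G$-invariant subbundle. The main theorem of [BEW] says that such a measure is then carried by the top Lyapunov subspace. Integrating the logarithmic derivative of the norm gives $R^{-1}\mathbb E\log\|Bw\|\to\lambda$. Together with (a), this proves (b). ∎

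### Coordinates and information

Locally choose a basis of $\mathcal T^*$ whose first $2+n$ members form a basis of $p(\mathcal T)^*$. A surface becomes a two-row matrix $(M_0|M_1|M_2)$ with blocks of widths $2,n,d$. We may arrange $\det M_0>0$. Then
$$c_1=M_0/\sqrt{\det M_0},\qquad c_2=M_0^{-1}M_2,\qquad c_3=M_0^{-1}M_1$$
are coordinates on $\mathcal M$, where $c_1$ is read in a chart of $G$. Their dimensions are $(d_1,d_2,d_3)=(3,2d,2n)$. Locally $G$ changes only $c_1$, translation by $\mathfrak R^2$ changes only $c_2$, and $c_3$ records the plane $P_x$.

Between two charts, $g\in G$ acts by $M\mapsto gM\phi$ with $\phi$ block triangular. So the new $c_i$ depends only on the old $c_i$ and $c_3$. Over compact sets, (F3) shows that this formula holds on balls of radius $\gg\|g\|^{-2}$, with first derivatives $O(\|g\|^2)$ and second derivatives $O(\|g\|^4)$. Up to bounded identifications, the diagonal blocks of the derivative are
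$$\operatorname{Ad}g\ \text{ on }V_1=\mathfrak{sl}_2,\qquad g\otimes1\ \text{ on }V_2=\mathfrak R^2,\qquad g\otimes B(g,x)\ \text{ on }V_3=H^2.\tag{2}$$

Fix a locally finite Borel partition of $\mathcal M$ into sets precompact in such charts. For $\mathbf r=(r_1,r_2,r_3)\ge0$, let $\mathcal P(\mathbf r)$ be its refinement by dyadic cubes of side $\asymp e^{-Rr_i}$ in $c_i$. For a partition $\mathcal P$, put $I_\nu(\mathcal P)(x)=-R^{-1}\log\nu(\mathcal P(x))$ and $I(\mathcal Q|\mathcal P)=I(\mathcal Q\vee\mathcal P)-I(\mathcal P)$. Set
$$\mathcal I(t,\mathbf r)=I_{a_{tR}\nu}(\mathcal P(\mathbf r))(a_{tR}x).$$
Markov's inequality gives two standard rules.

* **(I1)** If, off a set of small measure, each atom of $\mathcal P$ meets at most $e^{bR+o(R)}$ atoms of $\mathcal Q$, then $I(\mathcal Q)\preceq I(\mathcal P)+b$.
* **(I2)** If $\mathcal P'$ refines $\mathcal P$, then $I(\mathcal Q|\mathcal P)\succeq I(\mathcal Q|\mathcal P')$.

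Our first goal is the following statement.

**Proposition D.** $\mathcal I(0,(0,0,1))\succeq2n$.

It is trivial when $n=0$. In Sections 3–5 we assume $n>0$. If $d=0$, the second coordinate is omitted throughout.

## 3. The plane $P_x$ is far from algebraic planes

Along an orbit, the Hodge norm of a flat section is a function on the hyperbolic plane $\mathrm{SO}(2)\backslash G$.

**Lemma 3.** *There is $c>0$ such that every flat section $w\ne0$ of $H^1\otimes H^1\otimes\mathbb C$ satisfies*
$$\Delta\log\|w\|\ge c\,|\nabla\log\|w\||^2.$$
*For $w\in P\otimes P^\perp$, the left side has a positive lower bound over each compact subset of $\mathcal M$.*

*Proof.* Use normal coordinates $z$ at a point, and the Hodge inner product $(\cdot,\cdot)$ there. Normalize $|w|=1$ and write $\|w\|_z=|e^{S(z)}w|$ with $S(z)$ self-adjoint. Put $S_i=\partial_iS(0)$ and $m_i=(S_iw,w)$.

The period map to Siegel space is holomorphic, hence harmonic. Thus $\Delta S(0)=0$ and, up to orientation, $[J,S_1]=2S_2$ and $[J,S_2]=-2S_1$. Here $J$ is the Hodge star acting as a derivation, so $\|J\|\le2$. Taylor expansion gives
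$$\partial_i\log\|w\|=m_i,\qquad\Delta\log\|w\|=2\sum_i|S_iw-m_iw|^2.$$
Since $2m_2=([J,S_1-m_1]w,w)$, we have $|m_2|\le2|S_1w-m_1w|$, and symmetrically for $m_1$. Hence $\Delta\log\|w\|\gg\sum|S_iw|^2\ge\sum m_i^2$.

On $P\otimes P^\perp$ the eigenvalues of $S_i$ are $\pm1+\beta$ with $|\beta|<1$, by (F3). This proves the last claim. ∎

Call a plane $P'\subset H^1$ *algebraic* if it has a Plücker vector $\omega$ with coordinates in a number field $K$ of degree at most $\binom{2\mathsf g}2$. Its height is
$$\operatorname{ht}_x(P')=\Big(\operatorname{Norm}(\mathfrak a)^{-1}\prod_{\iota:K\to\mathbb C}\|\iota\omega\|_x\Big)^{1/[K:\mathbb Q]},$$
where $\mathfrak a$ is the ideal generated by the coordinates. We consider only planes that are graphs of maps $v:P_x\to P_x^\perp$. Along an orbit, $v$ is a flat section of $\operatorname{Hom}(P,P^\perp)\cong P\otimes P^\perp$.

**Lemma 4.** *There is $\kappa_0>0$ such that whp no algebraic plane has $\|v\|_x\le e^{-R/2}$ and $\operatorname{ht}_x\le e^{\kappa_0R}$.*

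*Proof.* **Counting.** By (F2), each $x$ is moved into a fixed compact set by some $g$ with $\|g\|\le Cf(x)^C$. Apply Liouville's inequality there. We obtain constants $C_0,N$ such that $\bar h=C_0f^{C_0}\operatorname{ht}$ is at least $2$, and distinct algebraic planes satisfy
$$\|v-v'\|_x\ge\max(\bar h,\bar h')^{-N}.$$
Let $\mathcal C_M(x)$ be the set of algebraic planes with $\|v\|\bar h^N\le M$. By this separation, it contains $O_M(1)$ planes in each dyadic range of $\bar h$. Let $\mathcal B_M(x)\subset\mathcal C_M(x)$ consist of those with $\|v\|\bar h^N\ge1/M$. Put $D=\|v\|\operatorname{ht}^{2N}$. For small $\vartheta>0$, summing geometric series gives
$$\sum_{\mathcal B_M(x)}D^{-\vartheta}+\sum_{\mathcal C_M(x)}\operatorname{ht}^{-\vartheta}\ll_{M,\vartheta}f(x)^{1/2}.\tag{3}$$

**Contraction.** Fix $\tau,b'$ with $\mathsf A_\tau f^{1/2}\le\frac14f^{1/2}+b'$. Take $\vartheta$ small. By Lemma 3, both $\operatorname{ht}^{-\vartheta}$ and $D^{-\vartheta}$ are superharmonic. The same lemma gives $\mathsf A_\tau D^{-\vartheta}\le(1-c)D^{-\vartheta}$ over $\{f^{1/2}\le8b'\}$, for some $c>0$.

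We may assume that $D^{-\vartheta}$ changes by a factor at most $2$ in time $\tau$. Then
$$\mathsf A_\tau(D^{-\vartheta}f^{1/2})\le D^{-\vartheta}(\tfrac12f^{1/2}+2b').$$
So for large $M'$, the operator $\mathsf A_\tau$ contracts $D^{-\vartheta}(f^{1/2}+M')$ by a uniform factor less than $1$. To see this, treat $f^{1/2}\le8b'$ and $f^{1/2}>8b'$ separately.

Circle averages of a superharmonic function decrease with the radius, so $\mathsf A_tD^{-\vartheta}\le\mathsf A_\tau^kD^{-\vartheta}$ for $t\ge k\tau$. Put $\psi=\min(D^{-\vartheta},L\operatorname{ht}^{-\vartheta})$. By (1), uniformly in $L$ and in the plane,
$$\int_0^1\psi(a_tu_sy)\,ds\ll\psi_t(y):=\min\big(e^{-c't}D^{-\vartheta}f^{1/2},\,L\operatorname{ht}^{-\vartheta}\big)(y).\tag{4}$$

**Tracing back.** Follow a plane of $\mathcal C_1(x)$ backwards along the geodesic for time $T$. If it leaves $\mathcal C_1$ between integer times $t$ and $t+1$, it lies in $\mathcal B_M(y)$ whenever $a_{-t}x=u_sy$ with $0\le s\le1$. Otherwise it lies in $\mathcal C_M(y)$ whenever $a_{-T}x=u_sy$. Here $M$ is a fixed constant. By $U$-invariance, (3) and (4),
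$$\int\sum_{\mathcal C_1}\psi\,d\nu\ll\sum_{t\ge0}e^{-c't}\int f\,d(a_{-t}\nu)+\int\sum_{\mathcal C_M}\psi_T\,d(a_{-T}\nu).$$
The first term is $O(1)$.

The second term tends to $0$ on average over $T$. Indeed, its integrand is $O(Lf^{1/2})$, so we may restrict to a compact set. There the planes of height above $X$ contribute $O(LX^{-\vartheta})$. The finitely many remaining planes contribute $o(1)$ outside any neighbourhood of the set where $P_y$ equals one of them. That closed set is $\mu$-null because $n>0$, so Lemma 1 applies.

Letting $L\to\infty$, we get $\int\sum_{\mathcal C_1}D^{-\vartheta}d\nu=O(1)$ uniformly on $\Omega$. Markov's inequality proves the lemma with $\kappa_0=1/(8N)$. ∎

## 4. Projections

Fix $\mathbf r_0$ whose coordinates satisfy $0<r_1,r_2<r_3$. Let $\ell>0$ be sufficiently small in terms of $\mathbf r_0$. Fix $t\in\mathbb R$ and $0<\tau\le\ell$.

Put $\nu'=a_{tR}\nu$. Let $s$ be uniform in $[0,1]$ and independent of $x$, and define $y$ by $a_{tR}x=u_sy$. By $U$-invariance, $y$ has law $\nu'$ and is independent of $s$.

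In each cell of $\mathcal P_*=\mathcal P(\mathbf r_0-5\ell(1,1,1))$, choose a base point independently, according to $\nu'$ conditioned on that cell. Let $\bar y$ be the base point in the cell of $y$. It also has law $\nu'$ and is independent of $s$. We identify the coordinate spaces with the spaces $V_i$ at $\bar y$.

We study the map $\Phi=a_{\tau R}u_s$. The Lyapunov exponents of the three blocks in (2) are
$$(2,0,-2),\qquad(\pm1,\text{ each }d\text{ times}),\qquad(\pm1+\lambda_j)_{j\le n}.$$
For $0<q\le1$, let $\chi_i(q)$ be the $\lceil qd_i\rceil$-th largest exponent of $V_i$. Then $\boldsymbol\chi=(\chi_1,\chi_2,\chi_3)$ is a step function with integral zero.

Apply Lemma 2 to the irreducible summands of $\wedge^jH$. It shows that $B(\Phi,\bar y)$ has singular values $e^{\lambda_j\tau R+o(R)}$. If $\lambda_j>\lambda_{j+1}$ or $j=n$, let $\varpi_j$ be the orthogonal projection of $H$ onto the $j$ most expanded singular directions. For each jump $q$ of $\chi_i$ define a map $\pi_{i,q}$ on $V_i$, of rank $qd_i$, as follows.

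* On $V_1$: the upper right entry, or the first row, of $u_sXu_{-s}$.
* On $V_2$: $v_1+sv_2$.
* On $V_3$: $\varpi_j(v_1+sv_2)$ if $q=j/2n\le1/2$, and $(v_1+sv_2,\varpi_jv_2)$ if $q=(n+j)/2n$.

Let $\pi_{i,1}$ be the identity. If $D_i$ is the $i$-th block of the derivative of $\Phi$ at $\bar y$, then
$$|\pi_{i,q}v|\le e^{-\chi_i(q)\tau R+o(R)}|D_iv|.\tag{5}$$
Let $q_*$ be the smallest jump of $\chi_3$. Since $\lambda_1>0$, we have $q_*\le1/4$.

For $\alpha>0$ define
$$J_{i,q}(\mathbf r,\alpha)=I_{\nu'}(\mathcal Q\,|\,\mathcal P(\mathbf r))(y),$$
where $\mathcal Q$ records $\pi_{i,q}c_i$ to accuracy $e^{-R(r_i+\alpha)}$. We use this only when $|\mathbf r-\mathbf r_0|_\infty\le4\ell$ and $\alpha\le4\ell$. The map $u_s$ sends each cell into boundedly many cells. So (I1) gives
$$J_{i,1}(\mathbf r,\alpha)=\mathcal I(t,\mathbf r+\alpha\mathbf e_i)-\mathcal I(t,\mathbf r)+o(1).\tag{6}$$

List all jumps $(i_k,q_k)$, $k=1,2,\dots$, with $q_k$ non-increasing. Let $\alpha_k$ be $\tau$ times the size of the $k$-th jump. Given $\mathbf r$, put $\mathbf r^0=\mathbf r+\tau\boldsymbol\chi(1)$ and $\mathbf r^k=\mathbf r^{k-1}+\alpha_k\mathbf e_{i_k}$.

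**Lemma 5.** *If $|\mathbf r-\mathbf r_0|_\infty\le2\ell$, then*
$$\mathcal I(t+\tau,\mathbf r)\succeq\int_0^1\mathcal I\big(t,\mathbf r+\tau\boldsymbol\chi(q)\big)\,dq+\sum_k\big(J_{i_k,q_k}-q_kJ_{i_k,1}\big)(\mathbf r^{k-1},\alpha_k).$$

*Proof.* For each $s$ we have $\Phi\nu'=a_{(t+\tau)R}\nu$. So the left side is $I_{\nu'}(\Phi^{-1}\mathcal P(\mathbf r))(y)$.

By the triangular form of $\Phi$ and the derivative bounds, an atom of $\Phi^{-1}\mathcal P(\mathbf r)$ meets $O(1)$ cells of $\mathcal P_*$. On such a cell, replace $\Phi$ by the affine map with diagonal blocks $D_i$. The error in $c_i$ is $e^{-2Rr_i+O(\ell R)}$, plus $e^{-Rr_3+O(\ell R)}$ if $i\ne3$. Both are smaller than $e^{-Rr_i}$.

Let $\mathcal Q_k$ be the partition used to define $J_{i_k,q_k}(\mathbf r^{k-1},\alpha_k)$. By (5), the atom meets only $e^{o(R)}$ atoms of $\mathcal P(\mathbf r^0)\vee\bigvee_k\mathcal Q_k$. Moreover, $\mathcal P(\mathbf r^{k-1})$ determines $\mathcal Q_1,\dots,\mathcal Q_{k-1}$ up to boundedly many choices. The chain rule, (I1) and (I2) now give
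$$\mathcal I(t+\tau,\mathbf r)\succeq\mathcal I(t,\mathbf r^0)+\sum_kJ_{i_k,q_k}(\mathbf r^{k-1},\alpha_k).$$
Use (6) and sum by parts. ∎

Write $|A|_\delta$ for the number of $\delta$-cubes meeting $A$. Let $s_1,\dots,s_m$ be independent copies of $s$. Let $\pi^l_{i,q}$ be the corresponding projections, all at the same $\bar y$.

**Lemma 6.** *Let $m$ be a sufficiently large fixed integer. Uniformly over bounded sets $A\subset V_i$ and $\delta>0$,*
$$\max_l|\pi^l_{i,q}A|_\delta\ge e^{-o(R)}|A|_\delta^{\,q}.$$
*If $i=3$, $q=q_*$ and $A$ lies within $\delta$ of an affine hyperplane, the exponent can be increased to $q_*'=\frac{2n}{2n-1}q_*$.*

*Proof.* For $q=1/2$, two projections with separated $s_l$ determine a point. On $V_1$, three projections of rank one determine a point, and three of rank two satisfy the Loomis–Whitney inequality. The remaining projections are on $V_3$. Their kernels are determined by a point $\omega$ of the variety $\mathcal F$ which is the product of $\mathbb P^1$, recording $s$, and a symplectic flag variety.

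**Generic ranks.** A generic isotropic or coisotropic subspace of $H$ is in general position with respect to a given subspace. Indeed, the given subspace is spanned by members of a symplectic basis, and all minors of a generic symmetric matrix are nonzero. This settles the Lagrangian case. The other cases follow by taking subspaces and by duality.

Let $0\ne W\subsetneq V_3$. For generic $s$, the kernel of $v_1+sv_2$ on $W$ has dimension at most $\frac12\dim W$. So for generic $\omega$:

* if $q=j/2n<1/2$, the rank of $\pi_{3,q}$ on $W$ is at least $\min(\frac12\dim W,j)$;
* if $q=(n+j)/2n$ with $0<j<n$, its kernel on $W$ has dimension at most $\max(\frac12\dim W-j,0)$.

In both cases the rank is strictly greater than $q\dim W$. For $q=q_*$, the map is surjective on a given hyperplane, and its rank is strictly greater than $q'_*\dim W$ when $\dim W<2n-1$.

Put $m_0=4n^2$, which bounds the dimensions of the Grassmannians of $V_3$. Counting dimensions of incidence varieties gives a proper subvariety $Y\subset\mathcal F^m$ with the following property. Off $Y$, for *every* $W$, all but $m_0$ of the projections have generic rank on $W$.

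**Brascamp–Lieb.** Let $L_l$ be surjective linear maps on a space $V$, and let $b>0$. Suppose $\dim W\le b\sum_l\dim L_lW$ for all $W\subset V$, with equality for $W=V$. Then
$$|A|_\delta\le C\prod_l|L_lA|_\delta^b$$
by [BCCT]. The constant $C$ is locally bounded in the maps [BBFL, Thm. 1.1]. For rational $b$ it can be taken semialgebraic in the maps, by Lieb's Gaussian formula (see [BCCT]).

For large $m$, the strict inequalities above verify the hypothesis off $Y$ for $V=V_3$ and $b=1/(mq)$. For a hyperplane $V$, keep $m-m_0$ projections that are surjective on it and take $b=1/((m-m_0)q'_*)$. The space of hyperplanes is compact. So the worst constant is a semialgebraic function, locally bounded off $Y$. It is therefore bounded by a constant times a negative power of the distance to $Y$.

**Distance to $Y$.** It remains to show that this distance is at least $e^{-o(R)}$. The forms of a fixed degree on $\mathcal F$, in its Segre–Plücker embedding, make up an irreducible representation $\varrho$ of $\mathrm{SL}_2\times\mathrm{Sp}(H)$. Let $\mathbf g=(\Phi,B(\Phi,\bar y))$. The top singular value of $\varrho(\mathbf g)$ is simple, with an exponential gap. The component of a form $w$ in the corresponding direction is its value at $\omega$. Thus
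$$\|\varrho(\mathbf g)w\|\ll\|\varrho(\mathbf g)\|\,\big(|w(\omega)|+e^{-cR}\|w\|\big).$$
By Lemma 2, $|w(\omega)|\ge e^{-o(R)}\|w\|$ whenever $(\bar y,w)$ is independent of $s$. Apply this, one variable at a time, to a nonzero multihomogeneous form vanishing on $Y$. ∎

**Lemma 7.** *Fix $\mathbf r$ and omit it from the notation.*

*(a) $J_{i,q}(\alpha)\succeq qJ_{i,1}(\alpha)$.*

*(b) For $0<\gamma<2n$ there are $c,\epsilon\in(0,1)$, depending only on $\gamma$ and $\mathcal M$, such that whp at least one of the following inequalities fails:*
$$J_{3,1}(\alpha)\ge(\gamma-\epsilon)\alpha,\qquad J_{3,1/2}(\alpha)\le(\gamma/2+\epsilon)\alpha,$$
$$J_{3,1}(c\alpha)\ge(c\gamma-\epsilon)\alpha,\qquad J_{3,q_*}(c\alpha)\le(q_*c\gamma+\epsilon)\alpha.$$

*(c) $J_{1,1/3}(\alpha)\succeq\alpha$.*

*Proof.* Parts (a) and (b) begin in the same way. Suppose the event to be excluded has probability bounded below. Condition on $\bar y$ and on the $\mathcal P(\mathbf r)$-cell of $y$. We can choose them so that the event still has probability at least some $p_0>0$, and Lemma 6 still holds.

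Let $\theta$ be the conditional law of $c_i(y)$, rescaled to unit size. It does not depend on $s$. The event says that the rescaled point lies in a set $A_s$. Put $A=\bigcap_{l\le m}A_{s_l}$. By Jensen's inequality, $\mathbb E\,\theta(A)\ge p_0^m$. So $\theta(A)\gg1$ with probability bounded below. Put $\delta=e^{-\alpha R}$.

(a) By pigeonholing, we may take the event to be $\{J_{i,q}\le b_1,\ J_{i,1}\ge b_2\}$, with constants $b_1<qb_2$. Then $|A|_\delta\gg e^{b_2R}$, while $|\pi^l_{i,q}A|_\delta\ll e^{b_1R}$ for all $l$. This contradicts Lemma 6.

(b) Choose $c$ with $n(1-c)>\gamma/2$. Put $\rho=\delta^c$ and $\kappa=c\gamma(q'_*-q_*)/2$. Take $m$ large enough for Lemma 6, with $(m-2)\kappa\ge n$. We choose $\epsilon$ last.

Call the $\rho$-neighbourhood of an affine hyperplane a *slab*. Successively remove slabs whose remaining $\theta$-mass is at least $\delta^\kappa$. At most $\delta^{-\kappa}$ slabs are removed. The remaining measure $\theta'$ gives every slab mass less than $\delta^\kappa$. This construction does not involve the $s_l$.

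*Case 1: half the mass of $A$ was removed.* Then some slab contains a subset $A'\subset A$ of mass $\gg\delta^\kappa$. The last two inequalities in (b) give
$$|A'|_\rho\gg\delta^{-c\gamma+\epsilon+\kappa},\qquad|\pi^l_{3,q_*}A'|_\rho\ll\delta^{-q_*c\gamma-\epsilon}.$$
For $\epsilon<\kappa/2$ this contradicts the hyperplane case of Lemma 6.

*Case 2: $\theta'(A)\gg1$.* Write $\pi_l(v)=v_1+s_lv_2$. After discarding tuples of arbitrarily small probability, the $s_l$ are separated by a constant. For $l\ge3$, the map $\pi_l$ is then proportional to $\pi_1+t_l\pi_2$, where $t_l=(s_l-s_1)/(s_2-s_l)$. The factor of proportionality and $t_l$ are bounded away from $0$ and $\infty$.

Let $\theta_2=\pi_2\theta'$, and let $\Theta$ be the convolution of its dilates by $t_3,\dots,t_m$. For a bounded interval $I$ and $|\zeta|\ge1/\rho$, the slab bound gives
$$\int_I|\hat\theta_2(u\zeta)|^2du\ll(\theta_2\times\theta_2)\{|\zeta\cdot(z-z')|\le1\}\ll\delta^\kappa.$$
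Integrate over $t_3,\dots,t_m$ and apply Markov's inequality. After discarding another set of tuples of small probability,
$$\int_{|\zeta|\le1/\delta}|\hat\Theta|^2\ll\rho^{-n}+\delta^{(m-2)\kappa-n}\ll\rho^{-n}.$$
By Plancherel and Cauchy–Schwarz, every set $E\subset H$ therefore satisfies
$$|E|_\delta\gg\Theta(E)^2\,\delta^{-n(1-c)}.\tag{7}$$

Put $N_0=\delta^{-\gamma/2}$, and let $K$ denote any quantity of the form $\delta^{-O_m(\epsilon)}$. Each $\pi_lA$ meets $O(\delta^{-\epsilon}N_0)$ cubes. Form a bipartite graph on the cubes meeting $\pi_1A$ and those meeting $\pi_2A$. Join two cubes if the part of $A$ above them has $\theta'$-mass at least $\delta^{\gamma+3\epsilon}$. The non-edges carry total mass $O(\delta^\epsilon)$, and each edge carries mass $O(\delta^{\gamma-\epsilon})$. So there are at least $N_0^2/K$ edges.

The Balog–Szemerédi–Gowers path lemma [TV, Cor. 6.20] gives vertex sets $X',Y'$, one on each side, of size at least $N_0/K$. Every pair in $X'\times Y'$ is joined by at least $N_0^2/K$ paths of length three. In particular, vertices of $Y'$ have degree at least $N_0/K$, and so $\theta_2(Y')\ge1/K$.

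Along such a path,
$$z+t_lw=(z+t_lw')-(z'+t_lw')+(z'+t_lw).$$
Each bracket takes at most $KN_0$ values at scale $\delta$. Given $(z,w)$, the three values determine the path up to $O(1)$ choices. Hence $|X'+t_lY'|_\delta\le KN_0$ for all $l\ge3$.

Apply Plünnecke's inequality [TV, §6.5] in $\delta\mathbb Z^n$ to $X'$ and $\bigcup_lt_lY'$. It shows that $E=t_3Y'+\dots+t_mY'$ has $|E|_\delta\le KN_0$. But $\Theta(E)\ge1/K$. For small $\epsilon$ this contradicts (7).

(c) The functional $\pi_{1,1/3}$ takes the value $1$ on the generator of $U$. So an atom of $\mathcal Q\vee\mathcal P(\mathbf r)$ has $\gg e^{\alpha R}$ disjoint $U$-translates inside boundedly many neighbouring cells of $\mathcal P(\mathbf r)$. These translates have equal mass. By bounded overlap, the neighbours of the cell of $y$ have total mass at most $e^{o(R)}$ times the mass of that cell. ∎

## 5. Proof of Proposition D

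Define
$$h(\mathbf r)=\sup\{b:\mathcal I(0,\mathbf r)\succeq b\}.$$
Since $\Omega$ is invariant under $a_t$, we have $\mathcal I(t,\mathbf r)\succeq h(\mathbf r)$ for every $t$. The function $h$ is homogeneous of degree one. By (I1) it is Lipschitz, with $0\le\partial_ih\le d_i$.

Let $\mathbf r_0$, with $0<r_1,r_2<r_3$, be a point where $h$ is differentiable. Let $\boldsymbol\gamma$ be the gradient there, so that $h(\mathbf r_0)=\boldsymbol\gamma\cdot\mathbf r_0$.

**Step 1: $\gamma_1=3$ and $\gamma_3\in\{0,2n\}$.**

Put $e(t,\mathbf r)=\mathcal I(t,\mathbf r)-\boldsymbol\gamma\cdot\mathbf r$. Given $\varepsilon>0$, choose $\ell$ so small that
$$e(t,\mathbf r)\succeq-\varepsilon\ell\qquad\text{whenever }|\mathbf r-\mathbf r_0|_\infty\le5\ell.\tag{8}$$
By the definition of $h$, there is an admissible sequence along which the event $\mathcal E=\{e(0,\mathbf r_0)\le\varepsilon\ell\}$ has probability bounded below. The following statements hold whp on $\mathcal E$, with constants independent of $\varepsilon$ and $\ell$.

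Since $\int\boldsymbol\chi=0$, Lemma 5 holds with $e$ in place of $\mathcal I$. The terms in its sum are $\succeq0$ by Lemma 7(a), and those in its integral satisfy (8). So if its left side is $O(\varepsilon\ell)$, then every term on its right side is $O(\varepsilon\ell)$.

Apply this once for each value of $\boldsymbol\chi$. We get
$$e(-t,\mathbf r_0+t\mathbf w)=O(\varepsilon\ell)\tag{9}$$
for each fixed $t\in[0,\ell]$ and each fixed $\mathbf w$ in the convex hull of the values of $\boldsymbol\chi$.

This convex hull is a neighbourhood of $0$. Indeed, only $\chi_3$ jumps at $q_*$. At $1/3$, $\chi_1$ jumps and $\chi_2$ does not. At $1/2$, $\chi_2$ jumps. So the values span affinely, and $0$ is their barycentre with positive weights.

Now work at time $-\ell$, and let $\alpha$ be a small fixed multiple of $\ell$. Given a jump $(i_k,q_k)$, choose $\tau$ and $\mathbf r$ in Lemma 5 so that $\alpha_k=\alpha$ and $\mathbf r^{k-1}=\mathbf r_0$. Then (9) applies at $(-\ell+\tau,\mathbf r)$. Using also (6), we obtain
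$$J_{i,1}(\mathbf r_0,\alpha)=\gamma_i\alpha+O(\varepsilon\ell),\qquad J_{i,q}(\mathbf r_0,\alpha)=q\gamma_i\alpha+O(\varepsilon\ell).\tag{10}$$
The same holds with $c\alpha$ in place of $\alpha$.

Since $\varepsilon$ is arbitrary, Lemma 7(c) forces $\gamma_1=3$. Lemma 7(b) excludes $0<\gamma_3<2n$. Among its four quantities only $J_{3,q_*}$ depends on $\tau$, so the different choices of $\tau$ cause no conflict.

**Step 2: if $r_3=1$ and $r_1,r_2\le\beta$ with $\beta$ small enough, then $\gamma_3\ne0$.**

Suppose $\gamma_3=0$, so that $h(\mathbf r_0)=O(\beta)$. Keep the sequence from Step 1, with $\varepsilon$ small. Put
$$\nu'=a_{-\ell R}\nu,\qquad\delta=e^{-\alpha R},\qquad T=\sqrt\beta\,R.$$
By (F3), we can fix $\lambda'<1$ larger than all exponents on $P^\perp$. By (9), (10) and Lemma 2(a), there is a set $A_0$, of $\nu'$-measure bounded below and inside a fixed compact set, whose points have three properties.

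* Their $\mathcal P(\mathbf r_0)$-cell $Q$ has $\nu'(Q)\ge e^{-O(\beta R)}$.
* Their $\mathcal P(\mathbf r_0+\alpha\mathbf e_1)$-cell has measure at most $\delta^{5/2}\nu'(Q)$.
* Transport by $a_{-T}$ has norm at most $e^{\lambda'T}$ on $P^\perp$. Being symplectic, so does its inverse.

The cells $Q$ in which $A=A_0\cap Q$ has relative measure $\gg1$ have total measure $\gg1$. Fix one. We show that all its points are close to an algebraic plane of small height.

For $x\in Q$, consider the condition $|\langle\eta_x,\eta_y\rangle|\le\delta e^{-r_1R}$ on $y\in Q$. It confines $c_1(y)$ to a neighbourhood of a smooth surface, covered by $O(\delta^{-2})$ subcells. So it holds on a proportion $O(\delta^{1/2})$ of $A$.

Let $x'=u_{s_x}x$ be the first return of $x$ to $A$ under iteration of $u_{e^{2T}}$. The return map preserves $\nu'|_A$. By Kac's lemma, $s_x=e^{2T+O(\beta R)}$ for most $x\in A$. We can therefore choose $x,y\in A$, both with such return times, such that
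$$|\langle\eta_{x'},\eta_y\rangle|\ge e^{-2\beta R},\qquad|\langle\eta_{y'},\eta_x\rangle|\ge e^{-2\beta R}.$$

Trivialize $H^1$ over the chart. Let $\phi_x\in\mathrm{Sp}(2\mathsf g,\mathbb Z)$ be transport from $x$ to $x'$. Since $u_s=a_Tu_{se^{-2T}}a_{-T}$, its norm on $P_x^\perp$ is at most $e^{2\lambda'T+O(\beta R)}$. On $P_x$, omitting $p$ from the notation, it sends $\xi_x+s_x\eta_x$ to $\xi_{x'}$ and $\eta_x$ to $\eta_{x'}$. Thus
$$\phi_x=-s_x\langle\,\cdot\,,\eta_x\rangle\eta_{x'}+O\big(e^{2\lambda'T+O(\beta R)}\big).$$
The same holds for $y$. For small $\beta$, the product $\phi=\phi_y\phi_x$ therefore has $|\operatorname{tr}\phi|\ge e^{4T-O(\beta R)}$.

Let $z\in Q$. The planes at $x,x',y,y'$ are within $O(e^{-R})$ of $P_z$. So, up to an error $e^{-R+O(T)}$, the matrices $\phi^{\pm1}$ are block diagonal for $P_z\oplus P_z^\perp$. Their blocks on $P_z^\perp$ have norm at most $e^{4\lambda'T+O(\beta R)}$.

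A matrix in $\mathrm{SL}_2$ plus its inverse is its trace times the identity. Hence the integer matrix $\psi=\phi+\phi^{-1}$ is within $e^{-R+O(T)}$ of a block diagonal matrix which is scalar on $P_z$. The absolute value of that scalar is large, and exceeds twice the norm of the other block.

It follows that the spectral plane $P'$ of the two largest eigenvalues of $\psi$ is within $e^{-R+O(T)}$ of $P_z$. Its Plücker vector is an eigenvector for a simple eigenvalue of $\wedge^2\psi$. By Cramer's rule, $P'$ is algebraic of height $e^{O(T)}$. For small $\beta$ this contradicts Lemma 4.

**Conclusion.** Take points of differentiability $(r_1,r_2,1)\to(0,0,1)$. At these points $\gamma_3=2n$, so $h\ge2n$. Hence $h(0,0,1)=2n$. ∎

## 6. Proof of Theorems B and C

Now $\mathcal M$ has any rank. By Lemma 1 it suffices to treat an ergodic $\nu\in\Omega$. By tightness of $\Omega$, $\nu$-almost no surface has a horizontal saddle connection. So the group $\{a_t\}\ltimes\mathfrak R$ acts on $\nu$, and the stabilizer $\mathcal S$ is closed. Let $Z$ be the identity component of $\mathcal S\cap\mathfrak R$. Put $w=\dim Z$, and let $Z^\perp$ be its complement for a fixed inner product on $\mathfrak R$.

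We will show that $\mathcal S$ has elements outside $Z$ arbitrarily close to the identity.

Choose a compact set $\mathcal K$ of measure close to $1$, consisting of Birkhoff generic points without horizontal saddle connections. By the maximal ergodic theorem, there is a set $E$ of positive measure such that
$$|\{s\in[0,S]:u_sx\notin\mathcal K\}|\le S/100\qquad(x\in E,\ S>0).\tag{11}$$
We may assume that $E$ lies in a very small ball about a point $(\xi_0,\eta_0)$.

Choose a splitting $\mathcal T=\mathbb R\eta_0\oplus\mathbb R\xi_0\oplus\mathfrak R\oplus H_0$. For $x=(\xi,\eta)$ nearby, scale $\eta$ so that its $\eta_0$-coefficient is $1$. Let $\sigma(x)\in\mathbb R\times\mathfrak R$ consist of its next two components. The map $(c_3,\sigma)$ is a submersion.

**Lemma 8.** *For all large $T$ there are $x,y\in E$ at distance at most $1/T$ such that:*

* *$|c_3(y)-c_3(x)|\ll e^{-3T}$;*
* *the component of $\sigma(y)-\sigma(x)$ in $Z$ has norm at most $e^{-T}$;*
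* *its component in $\mathbb R\times Z^\perp$ has norm at least $e^{-T}$.*

*Proof.* Suppose this fails along a sequence $T\to\infty$. Then, over each $c_3$-cube of side $e^{-3T}$, the values of $\sigma$ on $E$ are covered by $T^{O(1)}e^{wT}$ balls of radius $e^{-T}$. Let $\widehat E$ be the set of points of the chart whose $(c_3,\sigma)$ agrees with that of a point of $E$ to within $(Ce^{-3T},Ce^{-T})$. Since $\mu$ is a smooth measure,
$$\mu(\widehat E)\le T^{O(1)}e^{-(d-w+1)T}.\tag{12}$$

For a lower bound, go back to time $-T$. The measure $a_{-T}\nu$ is invariant under $U\times Z$, so its conditional measures on local orbits of this group are Lebesgue. By tightness, one of finitely many fixed flow boxes contains a part of $a_{-T}E$ of measure $\gg1$. Keep only the local orbits in which this part has Lebesgue measure $\gg1$. The remaining set $E'$ still has measure $\gg1$. By Proposition D, it meets $e^{10nT-o(T)}$ local orbits whose $c_3$-coordinates are $e^{-5T}$-separated.

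Fix a small $\epsilon$. Thicken the part of $E'$ in each of these local orbits to the set of points $g(x'+(v_1,v_2))$, where

* $g$ is lower triangular and $\epsilon$-close to the identity;
* $v_1\in Z^\perp$ and $|v_1|\le\epsilon e^{-T}$;
* $v_2\in\mathfrak R$ and $|v_2|\le\epsilon$.

These directions are complementary to $U\times Z$ in a level set of $c_3$. So each thickened set has volume $\gg e^{-(d-w)T}$ in its level set. Thicken also by $\epsilon e^{-5T}$ in $c_3$. The resulting sets are disjoint, and their union has $\mu$-measure at least $e^{-(d-w)T-o(T)}$.

The map $a_T$ contracts $v_2$ by $e^{-T}$ and the lower left entry of $g$ by $e^{-2T}$. It expands $v_1$ to size at most $\epsilon$. Neither $v_1$ nor the diagonal part of $g$ affects $(c_3,\sigma)$. The last thickening grows to $O(e^{-3T})$, by (F3). So $a_T$ maps the union into $\widehat E$. Since $a_T$ preserves $\mu$, this contradicts (12). ∎

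*Proof of Theorem C.* Write the pair from Lemma 8 as
$$y=g(x+v+e),\qquad v=(v_1,v_2)\in\mathfrak R^2,\qquad|e|\ll e^{-3T},$$
where $g=(g_{ij})\to1$ and $v\to0$. Let $\kappa=|(g_{21},v_2)|$. Then
$$\sigma(y)-\sigma(x)=(g_{21},v_2)+O\big((\epsilon_0+o(1))\kappa+e^{-3T}\big),$$
where $\epsilon_0$ is the radius of the ball containing $E$. Hence $\kappa\ge e^{-T}/2$, and the component of $(g_{21},v_2)$ in $\mathbb R\times Z^\perp$ has norm at least $\kappa/2$.

Fix a small $\rho>0$ and put $S=\rho/\kappa$. For $s\in[S/2,S]$ define
$$m_s=g_{22}-g_{21}s,\qquad s'=(g_{11}s-g_{12})/m_s.$$
A matrix computation gives
$$u_{s'}y=\begin{pmatrix}m_s^{-1}&0\\g_{21}&m_s\end{pmatrix}\big(u_sx+(v_1+sv_2,\,v_2)+u_se\big).$$
The derivative $ds'/ds=m_s^{-2}$ is close to $1$. By (11) we can choose $s$ with both $u_sx$ and $u_{s'}y$ in $\mathcal K$. By (F3), $|u_se|\ll S^2e^{-3T}\to0$.

Pass to a subsequential limit, using (F5) and the continuity of straight paths. We get $x_\infty,y_\infty\in\mathcal K$ with
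$$y_\infty=a_t\operatorname{Rel}_zx_\infty,\qquad(1-e^{-t},z)=\lim s\,(g_{21},v_2).$$
The element $a_t\operatorname{Rel}_z$ is $O(\rho)$-close to the identity and does not lie in $Z$. It normalizes $U$ and is continuous on an open set of full $\nu$-measure. So $y_\infty$ is generic both for $\nu$ and for $a_t\operatorname{Rel}_z\nu$. Thus $a_t\operatorname{Rel}_z\in\mathcal S$.

Since $\rho$ is arbitrary, the Lie algebra of $\mathcal S$ is larger than $Z$. It meets $\mathfrak R$ exactly in $Z$. So $\mathcal S$ contains a one-parameter group $\{\operatorname{Rel}_za_t\operatorname{Rel}_{-z}\}_t$ for some $z\in\mathfrak R$.

By (F1), $\operatorname{Rel}_{-z}\nu=\mu_{\mathcal N}$ for some affine invariant $\mathcal N\subset\mathcal M$. Then
$$a_{-t}\nu=\operatorname{Rel}_{e^{-t}z}\mu_{\mathcal N}\to\mu_{\mathcal N}.$$
Since $\nu\in\Omega$, this forces $\mathcal N=\mathcal M$. Therefore $\nu=\operatorname{Rel}_z\mu=\mu$. ∎

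*Proof of Theorem B.* Let $\nu_t$ be the measure on the arc at time $t$, and let $\mathcal M=\overline{Gx}$. For each proper $\mathcal N$ we have $f_{\mathcal N}(x)<\infty$. By (F2) and (1), $\int f_{\mathcal N}\,d\nu_t$ is bounded as $t\to\infty$.

So any limit $\nu=\lim\nu_{t_j}$ is a probability measure, and the measures $a_{-t}\nu=\lim\nu_{t_j-t}$ are tight in $\mathcal M\setminus\mathcal N$. Applying $u_s$ shifts the parameter of the arc by $O(e^{-2t})$, up to an error in $G$ tending to the identity. Hence $\nu$ is $U$-invariant. Theorem C gives $\nu=\mu$. ∎

## 7. Proof of Theorem A

### Existence and support

Let $\Xi(y)\subset\mathbb R$ be the set of slopes of saddle connections of $y$ with $0<v_1\le1$. Put $h_s=\left(\begin{smallmatrix}1&0\\-s&1\end{smallmatrix}\right)$. Under $\mu$, the set $\Xi$ is a stationary point process. It is almost surely unbounded in both directions, by ergodicity of $h_s$. For $R=e^t$,
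$$\Xi(a_{-t}h_sx)=R^2(\mathbb S_R-s).$$
Rotation by $\pi/2$ conjugates $a_{-t}h_s$ to $a_tu_s$, so Theorem B applies to these arcs.

Fix $\omega\ge0$ in $C_c(\mathbb R)$ with integral $1$, and $\varphi\ge0$ continuous on $[0,\infty]$. Writing $z^+$ for the successor of $z$ in $\Xi(y)$, put
$$\Psi_\varphi(y)=\sum_{z\in\Xi(y)}\omega(z)\,\varphi(z^+-z).$$

For $\mu$-almost every $y$, no saddle connection has $v_1=1$, and parallel saddle connections stay parallel near $y$ in $\mathcal M$. This is because the exceptions lie in countably many proper analytic subsets. At such $y$, a small deformation creates no new saddle connection of bounded length. So $\Psi_\varphi$ is continuous at $y$.

By [EMa, Thms. 5.1, 5.2], for small $\epsilon>0$ the number of saddle connections of bounded length is $O(\operatorname{sys}^{-1-\epsilon})$, and $\sup_t\mathsf A_t(\operatorname{sys}^{-1-2\epsilon})(x)<\infty$. Here $\operatorname{sys}$ is the length of the shortest saddle connection. With (1), this makes $\Psi_\varphi$ uniformly integrable on our arcs. Hence
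$$\int_I\Psi_\varphi(a_{-t}h_sx)\,ds\to|I|\int\Psi_\varphi\,d\mu.$$
Taking $I$ slightly larger and slightly smaller than $[0,1]$ gives
$$R^{-2}\sum_i\varphi\big(R^2(s_{i+1}-s_i)\big)\to\int\Psi_\varphi\,d\mu.$$
So $N(R)\sim c_{\mathcal M}R^2$, where $c_{\mathcal M}\in(0,\infty)$ is the intensity of $\Xi$. The gaps converge in law to the gap of $\Xi$ at a typical point.

This law has a density. Indeed, $a_t$ multiplies slope differences by $e^{-2t}$. Given a Lebesgue null subset of $(0,\infty)$, Fubini's theorem and the invariance of $\mu$ show that almost no surface has a slope difference in that set. This proves (1).

By [SW], $x$ is a Veech surface exactly when $|v\wedge v'|$ is bounded below over non-parallel pairs of saddle connections. Such a bound is also a lower bound for the gaps of $\Xi$. If there is no such bound, an element of $G$ sends some pair to $(\frac12,0)$ and $(\frac12,\epsilon)$, with $\epsilon>0$ arbitrarily small. Gaps less than $3\epsilon$ then occur on a nonempty open subset of $\mathcal M$. This proves (3).

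### The tail

Put $r=\operatorname{rk}\mathcal M$ and $\overline F(t)=\int_t^\infty F_{\mathcal M}$. By stationarity,
$$V(t):=\mu\{\Xi\cap[0,t]=\emptyset\}=c_{\mathcal M}\int_t^\infty\overline F(u)\,du.$$
Since $\overline F$ is monotone, it suffices to prove $V(t)\asymp t^{-r}$. By $G$-invariance, $V(t)$ is the probability that no holonomy vector lies in a given triangle of area $t/2$ with a vertex at the origin.

**Upper bound.** Suppose $y$ has no holonomy vector in the triangle $\triangle=\{|v_2|\le v_1\le L\}$, where $L^2=t/2$ is large. Each horizontal separatrix is then the axis of an immersed copy of $\pm\triangle$ whose only singular point is its apex.

The inscribed disc has radius $\asymp L$, and the surface has area one. So the concentric unit disc is not embedded, and the centre lies in a cylinder of height $\gg L$. This cylinder has circumference $O(1/L)$.

Follow the axis back from the centre until it first meets the boundary of this cylinder. That boundary contains a singularity, so the meeting point is within $O(1/L)$ of a singularity. As the triangle has no singularity in its interior, the meeting point is within $O(1/L)$ of the apex.

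Let $\Gamma$ be the union, over all horizontal separatrices, of these cylinder boundaries and of the segments from the apex to the meeting point. This graph has total length $O(1/L)$. It contains $\Sigma$, and each of its components meets $\Sigma$.

Every corner of a complementary region has angle at most $\pi$. At a singularity this holds because each horizontal separatrix either starts along $\Gamma$ or starts inside one of the cylinders. By Gauss–Bonnet, the complementary regions are discs and annuli.

The group $H_1(\Gamma,\Sigma)$ is generated by paths of length $O(1/L)$ with endpoints in $\Sigma$. Each is homotopic in the surface to a chain of saddle connections of length at most $C/L$. So a class in $\mathcal T$ that vanishes on all such saddle connections vanishes on $\Gamma$. Its image in $H^1$ is then dual to a combination of the disjoint core curves of the annuli.

These classes therefore project to an isotropic subspace of the $2r$-dimensional symplectic space $p(\mathcal T)$. They have codimension at least $r$ in $\mathcal T$. Thus $y$ has $r$ saddle connections of length at most $C/L$ that are linearly independent in $\mathcal T^*$.

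Dozier [Do] proved that the surfaces with $r$ such independent saddle connections of length at most $\epsilon$ have measure $O(\epsilon^{2r})$. Hence $V(t)\ll L^{-2r}\asymp t^{-r}$.

**Lower bound.** Take a horizontally periodic $x_0=(\xi_0,\eta_0)\in\mathcal M$ with the largest possible number of horizontal cylinders. Let $W\subset\mathcal T$ be the annihilator of their core curves $\gamma_i$. By [Wr, Thm. 1.10 and §8], $W$ has codimension at most $r$, and each $w\in W$ is a combination $\sum w_i\gamma_i^*$ of the dual classes. The class $\eta_0$ lies in $W$, and its coefficients are the heights of the cylinders.

On $x_0$, every ray from a singularity within angle $\pi/4$ of the vertical reaches a core curve before meeting another singularity. This persists on a small neighbourhood $\mathcal O$ of $x_0$ in the cone over $\mathcal M$.

Consider the surfaces $y+(0,tw)$, where $y\in\mathcal O$ and $w\in W$ is near $\eta_0$. They are obtained from $y$ by inserting cylinders of height $\asymp t$ along the core curves. They have area $\asymp t$, and every saddle connection within $\pi/4$ of the vertical has length $\gg t$.

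Their period vectors fill a set of volume $\gg t^{\dim W}$. Each surface arises from boundedly many of these vectors. Indeed, the periods are read on saddle connections of bounded length, and on paths that cross one long cylinder vertically and have bounded length outside it. The systole is bounded below, so there are boundedly many homotopy classes of such paths.

Rescaling by $(Ct)^{-1/2}$ multiplies volume by $\asymp t^{-\dim\mathcal T}$. We obtain a set of unit-area surfaces of $\mu$-measure $\gg t^{\dim W-\dim\mathcal T}\ge t^{-r}$. None of them has a holonomy vector in a fixed triangle of area $\asymp t$. So $V(t)\gg t^{-r}$, which proves (2). ∎
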